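\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}{\mathfrak{e}}
\newcommand{\Ex}{\mathcal{E}}
\DeclareMathOperator*{\smin}{smin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Strict Convexity of the Shape Function]{Strict Convexity of the Shape Function for Directed Polymers in Continuous Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study directed polymers in discrete time and continuous space in dimension $1+1$, in a potential that is i.i.d.\ in time and has finite range of dependence in space. At positive temperature, we prove that the shape function is strictly convex, even for nonconvex self-interaction energies. At zero temperature, we prove that it can be flat only where it attains its trivial lower bound. In particular, it is strictly convex if the self-interaction energy is.
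\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Bakhtin and Dow \cite{BD} proved that shape functions of directed polymers in continuous space are differentiable. They left open the conjecture that these functions are strictly convex for strictly convex self-interaction energies. We prove this conjecture, and more, for potentials of finite range. The precise statements are Theorems~\ref{th:zero} and~\ref{th:pos}.

\begin{theorem}
For a large family of directed polymers in dimension $1+1$, in continuous space and discrete time, with a finite-range potential, the following holds.
\begin{enumerate}
\item At positive temperature, the shape function is strictly convex on $\R$.
\item At zero temperature, on any interval where the shape function is affine, it equals the convex envelope of the self-interaction energy plus the essential infimum of the potential.
\end{enumerate}
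\end{theorem}

\subsection{Polymers and shape functions}
Let $V:\R\to\R$ be the self-interaction energy and $(F_k(x))_{k\in\Z,x\in\R}$ the random potential. We call $F_k$ the $k$th \emph{layer}. The action of a path $\gamma:\{0,\dots,n\}\to\R$ is
\[
A^n(\gamma)=\sum_{k=0}^{n-1}\big(V(\Delta_k\gamma)+F_k(\gamma_k)\big),\qquad \Delta_k\gamma=\gamma_{k+1}-\gamma_k .
\]
The shape functions at temperatures $0$ and $1$ are
\begin{equation}\label{eq:shape}
\begin{aligned}
\Lambda_0(v)&=\lim_{n\to\infty}\frac1n\inf_\gamma A^n(\gamma),\\
\Lambda_1(v)&=-\lim_{n\to\infty}\frac1n\log\int e^{-A^n(\gamma)}\,d\gamma_1\cdots d\gamma_{n-1},
\end{aligned}
\end{equation}
where $\gamma_0=0$ and $\gamma_n=vn$. Other positive temperatures are obtained by rescaling $V$ and $F$. Both functions are convex. A nondegenerate interval on which one of them is affine is called a \emph{flat edge}.

\subsection{Strict convexity}
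For quadratic $V$, shear invariance makes both shape functions quadratic \cite{B16,BL}. For general $V$, the shear method gives differentiability \cite{BD}. It was extended to continuous time in \cite{BD2} and to nonsmooth Lagrangians by Bakhtin and Edidin \cite{BE}, who describe general strict convexity as a central open problem. Flat edges do exist in related models: they appear when the lowest weights percolate \cite{DL}, see also \cite{BE}, and in general ergodic environments \cite{HM}.

The closest earlier result is in the OpenAI manuscript \cite{OAI}, which proves strict convexity for undirected first passage percolation on $\Z^2$ with exponential weights; see \cite{AB} for further work on lattice first passage percolation. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted the differentiability part of \cite{OAI} to the corner growth model and announced work on strict concavity. These papers concern lattice models at zero temperature. We know of no previous strict convexity theorem for the model of \cite{BD} with general $V$, at either temperature.

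\subsection{The method, our assumptions, and open questions}
Suppose that $\Lambda\ge0$ vanishes exactly on $[-1,1]$. Let $m(n)$ be the mean cost of joining two points at time distance $n$ in a direction well inside this edge. A \emph{road} is a polymer confined to a tube of slope close to $\pm1$. Let $\tau(t)$ be the best mean cost, per time $t$, of roads of width $t$. Roughly speaking, we prove
\[
m(2^J)\le C\sum_{j\le J}(1+\tau(2^j)),\qquad \tau(t)\ge c,\qquad \tau(\delta_s2^s)\le C\delta_s\,m(2^s),
\]
where $\sum_{s\le J}\delta_s=o(\log J)$. Gronwall's inequality then gives $m(2^J)=J^{o(1)}$, which contradicts $m(n)\ge\log n$, a bound built into our definition of $m$.

Several ideas are shared with \cite{OAI}: roads directed near the two ends of the edge, a nonnegative defect for measuring their cost, a positive lower bound on this defect, independent spare roads, and the joining of parallel trials by oriented percolation. We measure the defect with averaged point-to-line energies, in the spirit of \cite{DH}. The argument in \cite{OAI} is a contraction from one scale to the next. Ours sums over all scales. It rests on a speed limit for cheap paths (Section~\ref{sec:speed}), which bounds $\delta_s$ by increments of the inverse of $\Lambda$, so that the sum telescopes. Positive temperature is handled by an entropy inequality for switching between Markov chains (Lemma~\ref{lem:switch}).

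We allow every polynomial $V$ of even degree with positive leading coefficient, and we assume no density or positive association for $F$. Two questions remain open. We do not treat potentials with long-range spatial dependence, which are allowed in \cite{BD}. We also prove no lower bound on the curvature of $\Lambda$.

\section{The setting and statements of main results}

\subsection{Zero temperature setting and main result}
We keep the assumptions of \cite{BD}:
\begin{itemize}
\item[(F0)] The layers $F_k$ are i.i.d.\ continuous stationary processes, bounded below by a constant, and $\E F_0(0)<\infty$.
\item[(V0)] $V\in C^2(\R)$, $\lim_{|x|\to\infty}V(x)=\infty$, and $\limsup_{|x|\to\infty}V''(x)/V(x)<\infty$.
\end{itemize}
Under these assumptions, the first limit in \eqref{eq:shape} exists a.s.\ for each $v$, and $\Lambda_0$ is deterministic, finite, convex and differentiable \cite[Theorems 2.1 and 2.2]{BD}.

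Let $V^{**}$ be the convex envelope of $V$. We add two assumptions:
\begin{itemize}
\item[(F1)] $\E|F_0(0)|^{1+\epsilon}<\infty$ for some $\epsilon\in(0,1]$, and there is $R$ such that $(F_0(x))_{x\le0}$ and $(F_0(x))_{x\ge R}$ are independent.
\item[(V1)] $V(x)/|x|\to\infty$ as $|x|\to\infty$, and $V-V^{**}$ is bounded.
\end{itemize}
Let $F_{\min}$ be the essential infimum of $F_0(0)$. Jensen's inequality gives $\Lambda_0\ge V^{**}+F_{\min}$.

\begin{theorem}\label{th:zero}
Assume {\rm(F0), (F1), (V0), (V1)}. Then $\Lambda_0=V^{**}+F_{\min}$ on every flat edge of $\Lambda_0$, and $V^{**}$ is affine there. In particular, if $V$ is strictly convex, then so is $\Lambda_0$.
\end{theorem}

\begin{remark}
If $F$ is constant, then $\Lambda_0=V^{**}+F_{\min}$ everywhere. So the exception in the theorem does occur. The example $V(x)=x^4$ shows that these hypotheses do not imply strong convexity.
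\end{remark}

\subsection{Positive temperature setting and main result}
Here \cite{BD} also requires:
\begin{itemize}
\item[(P)] $\E\sup_{|x|\le1/2}F_0(x)<\infty$, $\liminf_{|x|\to\infty}|V'(x)|>0$, and, for some $\theta\in(0,1)$, $\limsup_{|x|\to\infty}|V'(x)|/|V(x)|^\theta<\infty$.
\end{itemize}
Under (F0), (V0) and (P), the second limit in \eqref{eq:shape} exists a.s.\ for each $v$, and $\Lambda_1$ is deterministic, finite, convex and differentiable \cite[Theorems 2.3 and 2.4]{BD}.

\begin{theorem}\label{th:pos}
Assume {\rm(F0), (F1), (V0), (V1), (P)}. Then $\Lambda_1$ is strictly convex on $\R$.
\end{theorem}

\begin{remark}
Whenever these theorems give strict convexity, $\Lambda'$ is a homeomorphism of $\R$. Hence the effective Hamiltonian, the Legendre transform of $\Lambda$, is strictly convex and of class $C^1$.
\end{remark}

Section~\ref{sec:flat} introduces the tools and states three propositions. Section~\ref{sec:proofs} derives both theorems from them and proves the first two. The third is proved in Section~\ref{sec:roads}, using a percolation lemma from Section~\ref{sec:aux}.

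\section{A flat edge and its roads}\label{sec:flat}

We treat both temperatures $T\in\{0,1\}$ together and write $\Lambda=\Lambda_T$. From now on, we assume that $\Lambda$ has a flat edge. By (V1), $\Lambda$ is superlinear, so the maximal edge containing it is a compact interval $[v_0-\eta,v_0+\eta]$. Substitute $\gamma_k=v_0k+\eta\tilde\gamma_k$, subtract $F_{\min}$ from $F$, and add an affine function to $V$. The new potential still satisfies (F0) and (F1), and the new energy satisfies (V1). So we may assume
\begin{equation}\label{eq:norm}
F_{\min}=0,\qquad \Lambda\ge0,\qquad \{\Lambda=0\}=[-1,1].
\end{equation}
The constants $C,c>0$ depend only on this model and may change from line to line. With $\kappa=2\sup(V-V^{**})$, convexity of $V^{**}$ gives, for $x\le x'$ and $y'\le y$,
\begin{equation}\label{eq:monge}
V(y'-x)+V(y-x')\le V(y-x)+V(y'-x')+\kappa .
\end{equation}

\subsection{Pieces and gluing}
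A \emph{piece} consists of two endpoints $(k,x),(l,y)$ with $k<l$ and a Borel set $\Gamma$ of allowed values of $(\gamma_{k+1},\dots,\gamma_{l-1})$. Put
\[
\mathcal A(\gamma)=\sum_{k\le j<l}V(\Delta_j\gamma)+\sum_{k<j<l}F_j(\gamma_j).
\]
The \emph{cost} $a^\Gamma_{k,l}(x,y)$ of the piece is $\inf_\Gamma\mathcal A$ if $T=0$, and $-\log\int_\Gamma e^{-\mathcal A}$ if $T=1$. It does not involve the layers $k$ and $l$. We omit $\Gamma$ when there is no constraint, and we say that a piece lies in a region if all its paths do. Costs are upper semicontinuous in $(x,y)$, so nearly optimal endpoints can be chosen measurably among the rationals.

Since $V(x)\ge2|x|-C$, a piece all of whose paths have $\sum|\Delta_j\gamma|\ge D$ has cost at least
\begin{equation}\label{eq:lower}
D-C(l-k).
\end{equation}
Let $F_k^*(y)=\sup_{|z-y|\le T}F_k(z)$, an integrable random variable. A \emph{straight piece} consists of the paths within distance $1$ of a segment. If the slope is bounded, its cost is at most the sum of $C+F_j^*$ along the segment. This gives uniform integrability in \eqref{eq:shape}, so $\E a_{0,n}(0,vn)/n\to\Lambda(v)$.

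By (V1),
\begin{equation}\label{eq:smooth}
e^{-V(b)}\le C\int_{-1}^1e^{-V(b+z)}\,dz .
\end{equation}
Indeed, $V^{**}\le V^{**}(b)$ on $[b-1,b]$ or on $[b,b+1]$, unless $b$ is within distance $1$ of a minimizer of $V^{**}$. Therefore, a piece ending at $(k,y)$ and a piece starting at $(k+1,y')$, with $|y-y'|\le1$, can be \emph{glued}. We allow any positions within distance $1$ of $y$ and $y'$ at times $k$ and $k+1$. The resulting piece costs at most the sum of the two costs plus
\[
C+F_k^*(y)+F^*_{k+1}(y').
\]
In all our uses, $y,y'$ are independent of the potential at the junction, so each junction costs at most $C$ in mean.

\begin{lemma}\label{lem:mean}
If $X_0,X$ are bounded random variables, possibly depending on $F$, and $|X_0|\le1$, then
\[
\E a_{0,n}(X_0,X)\ge(n+1)\Lambda\Big(\frac{\E X}{n+1}\Big)-C\ge -C.
\]
\end{lemma}
\begin{proof}
Put $v=\E X/(n+1)$. Glue $q$ independent copies of the random piece, translating each to the endpoint of the previous one. Then glue a straight piece of duration $\lceil\varepsilon q\rceil$ that ends on the line $x=vk$. Its slope is bounded and tends to $v$ in probability as $q\to\infty$, so its mean cost is at most $C_v\varepsilon q+o(q)$. Divide by $q$, and let $q\to\infty$ and then $\varepsilon\to0$.
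\end{proof}

Let $B_k$ denote the constraint $|\gamma_j|<3k$ for all $j$, and define
\[
m(n)=\log(3n)+\max_{1\le k\le n}\ \sup_{|x|\le k/2}\big(\E a^{B_k}_{0,k}(0,x)\big)^+ .
\]
This function is nondecreasing, and gluing two pieces gives $m(2n)\le Cm(n)$.

Suppose that one piece ends at $(k,y)$ and another starts at $(k+n,y')$, where $n\ge4$ and $|y'-y|\le n/4$. We join them by a \emph{connector}: a translate of a piece with constraint $B_{n-2}$, together with its two junctions. It stays within distance $3n$ of $y$. Its mean cost is at most $Cm(n)$ if $y,y'$ are independent of the potential that it uses. At the beginning or end of a construction, the unnecessary junction is omitted.

\subsection{Blocks}
We will often use the following fact. Let $\sigma$ be a discrete random variable with entropy $H(\sigma)$, and let $(X_s)$ be random variables with $\E e^{X_s}\le1$ for every fixed $s$. Then
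\begin{equation}\label{eq:entropy}
\E X_\sigma\le H(\sigma).
\end{equation}
Indeed, if $p$ is the law of $\sigma$, then $\E[p(\sigma)e^{X_\sigma}]\le1$, and Jensen's inequality applies. Also, $n$ integer random variables with $\E\sum|\xi_k|\le nb$ have joint entropy at most $n\log(C(1+b))$.

Fix an integer $\ell\ge2$ and a slope $|w|\le2$. Cut a path on $[0,n\ell]$ into $n$ blocks of duration $\ell$. Let $i_k=\lfloor\gamma_{k\ell}\rfloor$ and $d_k=i_{k+1}-i_k$. Let $D_k$ be the least integer that exceeds $|d_k-w\ell|$ and all $|\gamma_{k\ell+s}-i_k-ws|$, $0<s<\ell$. The sequence $(i_k,d_k,D_k)$ is the \emph{skeleton} of the path.

Let $Y_k(i,d,D)$ be the infimum, over endpoints in $[i,i+1)$ and $[i+d,i+d+1)$, of the cost in block $k$ under the constraint $D_k=D$. Put $g(d,D)=\E Y_0(0,d,D)$. We write $Y_k$ and $g_k$ for the values along a skeleton. Pairs $(d,D)$ of infinite cost will not occur. By \eqref{eq:lower} and Lemma~\ref{lem:mean},
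\begin{equation}\label{eq:Ylower}
Y_k(i,d,D)\ge D-C\ell,\qquad g(d,D)\ge-C .
\end{equation}

The \emph{polymer of slope $w$} is a random path from $(0,0)$ to $(n\ell,wn\ell)$: a minimizer if $T=0$, and a sample from the Gibbs measure $\mu$ if $T=1$. Write $a=a_{0,n\ell}(0,wn\ell)$. We have $\E\sum|\Delta_j\gamma|\le Cn\ell$. For $T=1$, this follows from $\log\mu(e^{\sum|\Delta_j\gamma|})\le a+Cn\ell$. Hence the skeleton $\sigma$ has entropy at most $Cn\log\ell$. If $T=0$, then $\sum Y_k\le a$. If $T=1$, then $\sum Y_k\le a-\log\mu(\sigma)$. In both cases, for large $n$,
\begin{equation}\label{eq:sumY}
\E\sum_kY_k\le n\big(\ell\Lambda(w)+C\log\ell\big).
\end{equation}

The next lemma gives a rough convergence rate of the kind familiar from \cite{A}.

\begin{lemma}\label{lem:rate}
There is $\chi\in(0,1)$ such that the following holds.
\begin{enumerate}
\item[(a)] If a random path satisfies $\E(|\gamma_0|+\sum|\Delta_j\gamma|)\le Bn\ell$, then
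$\E\sum_k(g_k-Y_k)^+\le C_Bn\ell^\chi$.
\item[(b)] $m(n)\le Cn^{(1+\chi)/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix $Y=Y_0(0,d,D)$, and let $Y^{(j)}$ be its value when $F_j$ is replaced by $0$. Then $0\le Y-Y^{(j)}\le1+\nu(F_j)$. Here $\nu$ is the law at time $j$ of a nearly optimal path or Gibbs measure for $Y^{(j)}$, so it is independent of $F_j$. Thus the martingale differences of $Y$ with respect to the layers are bounded below by $-C$ and have bounded conditional moments of order $1+\epsilon$. This gives $\E e^{\theta(g(d,D)-Y)}\le C$ for $\theta=\ell^{-1/(1+\epsilon)}$. For a fixed skeleton, the $Y_k$ are independent. So \eqref{eq:entropy} bounds the sum in (a) by $C_Bn\theta^{-1}\log\ell$.

(b) For the polymer of slope $1$, part (a) and \eqref{eq:sumY} give $\E\sum g_k\le Cn\ell^\chi$, while $\sum d_k=n\ell$. Hence some $(d,D)$ satisfies $d>3\ell/4$ and $g(d,D)\le C\ell^{\chi-1}d$. For large $\ell$, \eqref{eq:Ylower} forces $d,D\le C\ell$, so $g(d,D)\le C\ell^\chi$. There is a similar block with $d<-3\ell/4$.

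To reach $(k,x)$ with $|x|\le k/2$, take $\ell=\lfloor\sqrt k\rfloor$. Glue translates of these two blocks, always moving toward the segment from $(0,0)$ to $(k,x)$. Begin with one step, and finish with a straight piece of duration between $\ell$ and $3\ell$. The result stays within $C\ell$ of the segment and has mean cost at most $Ck\ell^{\chi-1}+C\ell$.
\end{proof}

\subsection{Roads}
A \emph{road} of width $t$, duration $L$ and slope $w$ is the piece from $(0,0)$ to $(L,wL)$ with the constraint $|\gamma_k-wk|<t$. Let $\rho(t,L,w)$ be its mean cost. For integers $t\ge1$, set
\[
\tau(t)=\max_\pm\ \inf\Big\{\frac tL\big(1+\rho(t,L,w)^+\big):\ L\ge200t,\ \pm w\in\big[\tfrac34,\tfrac54\big]\Big\}<\infty .
\]
For $r\ge0$, let $v_\pm(r)=\max\{v:\Lambda(\pm v)\le r\}$. These functions are nondecreasing and tend to $1$ as $r\downarrow0$.

\begin{proposition}\label{pr:network}
For all $J\ge0$, $\ m(2^J)\le C\sum_{j=0}^J(1+\tau(2^j))$.
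\end{proposition}

\begin{proposition}\label{pr:rigid}
Suppose that $T=1$, or that $T=0$ and both $V^{**}(1)<0$ and $V^{**}(-1)<0$. Then $\tau(t)\ge c$ for all large $t$.
\end{proposition}

\begin{proposition}\label{pr:roads}
There are $C_1,\delta_0>0$ with the following property. Let $S=2^s$ be large, let $M\ge m(S)$, and put $r=M/S$. Suppose that $s^{45}r\le\delta_0$, and that $\delta\le\delta_0$ is a power of $2$ with
\begin{equation}\label{eq:delta}
\delta\ge s^{-2}+\sum_\pm\big(v_\pm(s^{45}r)-v_\pm(r)\big).
\end{equation}
Then $\tau(t)\le C_1rt$ for all integers $t\in[C_1\delta S,S/200]$.
\end{proposition}

\section{Proofs of Theorems \ref{th:zero} and \ref{th:pos}}\label{sec:proofs}

\subsection{Summation over scales}
We first show that the hypothesis of Proposition~\ref{pr:rigid} leads to a contradiction.

Let $\beta=2^{(1+\chi)/2}\in(1,2)$ and
\[
M_s=\sup_{i\ge0}\beta^{-i}m(2^{s+i}),\qquad r_s=2^{-s}M_s .
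\]
By Lemma~\ref{lem:rate}, $M_s$ is finite. Moreover, $M_s\le M_{s+1}\le\beta M_s$, so $r_{s+1}\le(\beta/2)r_s$. Let $\delta_s$ be the least power of $2$ that satisfies \eqref{eq:delta} with $r=r_s$. Then $\delta_s\to0$.

The intervals $[r_s,s^{45}r_s]$, $s_0\le s\le J$, cover each point at most $C\log J$ times. They lie in an arbitrarily small neighborhood of $0$ when $s_0$ is large. Since $v_\pm$ are monotone and continuous at $0$,
\begin{equation}\label{eq:telescope}
\sum_{s\le J}\delta_s=o(\log J).
\end{equation}

For large $j$, let $s=s(j)$ be the largest integer with $C_1\delta_s2^s\le2^j$. Then $s\ge j+8$, and Proposition~\ref{pr:roads} gives $\tau(2^j)\le C_12^{j-s}M_s$. Maximality gives $2^{j-s}\le2C_1\delta_{s+1}$. For a fixed $s$, the sum of $2^{j-s}$ over $j\le J$ with $s(j)=s$ is therefore at most $C\min(\delta_{s+1},2^{J-s})$. Propositions~\ref{pr:network} and~\ref{pr:rigid} now yield
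\[
m(2^J)\le C+C\sum_s\min(\delta_{s+1},2^{J-s})M_s\le U_J+o(M_J),
\]
where
\[
U_J=C+C\sum_{s<J}\delta_{s+1}M_s .
\]
For the terms with $s\ge J$, we used $M_s\le\beta^{s-J}M_J$, $\beta<2$, and dominated convergence.

Since $\beta>1$, we also have $\beta^{-i}U_{J+i}\le U_J+o(M_J)$ uniformly in $i\ge0$. Apply the bound on $m$ at $J+i$, multiply by $\beta^{-i}$, and take the supremum over $i$. This gives $M_J\le U_J+o(M_J)$. Hence, for large $J$,
\[
M_J\le2U_J,\qquad U_{J+1}\le(1+C\delta_{J+1})U_J .
\]
By \eqref{eq:telescope}, $M_J\le J^{o(1)}$. This contradicts $M_J\ge m(2^J)\ge J\log2$.

For $T=1$, this proves Theorem~\ref{th:pos}. For $T=0$, we know that $V^{**}\le\Lambda$, so we conclude that $V^{**}=0$ at one of the points $\pm1$. A supporting line of $V^{**}$ at that point also supports $\Lambda$ there. Since $\Lambda$ is differentiable, this line is horizontal. Thus $V^{**}\ge0$ everywhere, and $V^{**}=\Lambda=0$ on $[-1,1]$. Undoing the normalization proves Theorem~\ref{th:zero}. \qed

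\subsection{Excess and switching}
Write $\smin_yf(y)$ for $\inf f$ if $T=0$ and for $-\log\int e^{-f(y)}dy$ if $T=1$. For a horizon $N$, put $\Phi_N=0$ and, for $k<N$,
\begin{gather*}
\Phi_k(x)=F_k(x)+\smin_y\big(V(y-x)+\Phi_{k+1}(y)\big),\\
\ex_k(x,y)=F_k(x)+V(y-x)+\Phi_{k+1}(y)-\Phi_k(x).
\end{gather*}
If $T=0$, then $\ex_k\ge0$. If $T=1$, then $\pi_k(x,y)=e^{-\ex_k(x,y)}$ is a Markov transition density.

The numbers $\phi_n=\E\Phi_{N-n}(0)$ satisfy $\phi_n=o(n)$. Indeed, $\phi_n\le m(n)+C$ by \eqref{eq:smooth}. In the other direction, $a_*=\inf_ya_{0,n}(0,y)$ has mean at least $-C$ by Lemma~\ref{lem:mean}. For $T=1$, \eqref{eq:lower} gives $\int e^{-a_{0,n}(0,y)}dy\le2(Cn+a_*+1)e^{-a_*}$, so $\phi_n\ge-C\log(3n)$.

We take $N$ independent of $F$ and uniform on $\{N_0+1,\dots,2N_0\}$. Then $\E\Phi_k(0)-\E\Phi_{l}(0)\to0$ as $N_0\to\infty$ for fixed $k,l$. Each argument below involves finitely many roads, and $N_0$ is chosen last.

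Condition on $F$, on $N$, and on any auxiliary random choices. A \emph{route} is a path if $T=0$, and a Markov chain if $T=1$. We write $\langle\cdot\rangle$ for the average over routes. The \emph{excess} $\Ex\ge0$ of a route is $\sum_k\ex_k(\gamma_k,\gamma_{k+1})$ if $T=0$. If $T=1$, it is the expected sum of the relative entropies of its transition probabilities with respect to $\pi_k$.

\begin{lemma}\label{lem:route}
Let $\tau>\tau(t)$ and $n\le\max(100t,t/(2\tau))$. For each sign, there is $w$ with $\pm w\in[\frac34,\frac54]$ and the following property. On any time interval of length $n$, there is a route that stays at distance less than $t$ from any given line of slope $w$ and has $\E\Ex\le Cn\tau/t$.
\end{lemma}
\begin{proof}
Choose a road with $t(1+\rho^+)/L<\tau$. Then $n\le L/2$. If $T=0$, take a path that realizes its cost up to $1$. If $T=1$, take the chain $\pi$ started at $(0,0)$ and conditioned to stay in the tube at times $1,\dots,L-1$. Its excess is minus the logarithm of the probability of this event.

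In both cases, the mean excess for a given horizon $N'$ is at most $\rho+C+\phi_{N'-L}-\phi_{N'}$. For $T=1$, to see this, restrict the endpoint to $[wL-1,wL+1]$, apply Jensen's inequality to $\Phi_L$, which is independent of the earlier layers, and use \eqref{eq:smooth}.

Translate this construction so that it starts on the given line $b$ steps before the given interval, with $b$ uniform on the integers in $[0,L/2)$. Let $N'$ be the horizon measured from this start. Each value of $(b,N')$ has probability at most $2/(LN_0)$. Each step of the road falls in the interval for at most $n$ values of $b$. Since the excess of every step is nonnegative,
\[
\E\Ex\le\frac{2n}{LN_0}\sum_{N'}\big(\rho+C+\phi_{N'-L}-\phi_{N'}\big),
\]
where $N'$ runs over at most $N_0+L$ consecutive values. The terms with $\phi$ telescope to $o(N_0)$.
\end{proof}

\begin{lemma}\label{lem:switch}
Let $\alpha,\alpha'$ be independent routes on $[k,l]$ with values in an interval $I$. Suppose that $\alpha_k<\alpha'_k$ and $\alpha_l>\alpha'_l$ a.s., or that both inequalities are reversed. Let $u_k,\dots,u_l:\R\to(-\infty,\infty]$ be bounded below and satisfy
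\[
u_j(x)\le\smin_y\big(\ex_j(x,y)+u_{j+1}(y)\big),\qquad x\in I,\quad k\le j<l .
\]
Then
\[
\langle u_k(\alpha_k)\rangle\le\langle u_l(\alpha'_l)\rangle+4\big(\Ex(\alpha)+\Ex(\alpha')\big)+\kappa+3 .
\]
\end{lemma}
\begin{proof}
By symmetry, assume $\alpha_k<\alpha'_k$. Follow $\alpha$ before the first time at which $\alpha\ge\alpha'$, and follow $\alpha'$ from that time on.

Let $T=0$. At the switching step, $x<x'$ move to $y\ge y'$. Then \eqref{eq:monge} gives $\ex_j(x,y')\le\ex_j(x,y)+\ex_j(x',y')+\kappa$, and the claim follows.

Let $T=1$. We use the Gibbs inequality $-\log P(e^{-\varphi})\le Q(\varphi)+\mathrm{KL}(Q\|P)$. After the switch, it shows that $u_j$ exceeds the conditional mean of $u_{j+1}$ by at most the relative entropy of the step of $\alpha'$.

Before the switch, the routes are at $x<x'$. Let $Q$ be the law of their next positions $(y,y')$, so that the combined route moves to $z=\min(y,y')$. Put
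\[
p=\pi_j(x,\cdot),\quad p'=\pi_j(x',\cdot),\quad P=p\otimes p',\quad h=\mathrm{KL}(Q\|P),
\]
and let $q=Q(y\ge y')$ and $q^*=P(y\ge y')$. By \eqref{eq:monge},
\[
\varrho(z):=\frac{p'(z)}{p(z)}\int_z^\infty p(y)\,dy\le e^\kappa .
\]
Also $p(\varrho)=q^*$, and the density of $z$ under $P$ is at most $p(1+\varrho)$. With $f=\log(1+\varrho)\in[0,\kappa+1]$, we get
\[
P\big(e^{-u_{j+1}(z)-f(z)}\big)\le p(e^{-u_{j+1}})\le e^{-u_j(x)} .
\]
The Gibbs inequality, applied to $\varphi=u_{j+1}(z)+f(z)$, to $\varphi=-f(y)$, and to the indicator of $\{y\ge y'\}$, gives
\begin{gather*}
u_j(x)\le Q(u_{j+1}(z))+Q(f(z))+h,\\
Q(f(y))\le h+q^*,\qquad q^*\le2(q+h).
\end{gather*}
Since $Q(f(z))\le Q(f(y))+(\kappa+1)q$, we obtain
\[
u_j(x)\le Q(u_{j+1}(z))+4h+(\kappa+3)q .
\]
Average and sum over $j$. The switch occurs exactly once, so the averaged terms $q$ add up to $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:network}]
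Fix a large $n$ and $|v|\le1/2$. We bound $\E a^{B_n}_{0,n}(0,vn)$. Choose times $0=k_0<\dots<k_q=n-1$ whose successive gaps are
\[
8,16,\dots,2^p,\ G,\ 2^p,\dots,16,8,\qquad 2^p\le G<6\cdot2^p .
\]
For $0<i<q$, let $t_i$ be one eighth of the smaller gap adjacent to $k_i$. Lemma~\ref{lem:route} gives a route $\alpha^i$ on $[k_{i-1},k_{i+1}]$ with mean excess at most $C(1+\tau(t_i))$. It stays within $t_i$ of a line through $(k_i,vk_i)$ whose slope has sign $(-1)^i$.

For $i=0$ and $i=q$, we use the line of slope $(-1)^i$ through $(k_i,vk_i)$ on the single adjacent gap. If $T=1$, we perturb its points at positive times by independent uniform variables on $[-\frac12,\frac12]$. These two routes do not depend on $F$ and have mean excess at most $C$.

All slopes differ from $v$ by at least $1/4$, and all widths are at most one eighth of the adjacent gaps. So $\alpha^i$ and $\alpha^{i+1}$ are in opposite orders at times $k_i$ and $k_{i+1}$. All routes stay in $I=(-3n,3n)$.

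For $k<n$, put $u_k(y)=F_k(y)+a^{B_n}_{k,n}(y,vn)-\Phi_k(y)$ if $y\in I$, and $u_k(y)=\infty$ otherwise. These functions satisfy the hypothesis of Lemma~\ref{lem:switch}. Applying it on every gap, we obtain
\[
\E u_0(0)\le\E\langle u_{n-1}(\alpha^q_{n-1})\rangle+C+C\sum_{0<i<q}(1+\tau(t_i)).
\]
The left-hand side is at least $\E a^{B_n}_{0,n}(0,vn)-\E\Phi_0(0)$. The first term on the right is at most $C-\E\Phi_{n-1}(0)$. The two means of $\Phi$ differ by at most $1$ for large $N_0$. Finally, the $t_i$ are powers of $2$ not exceeding $n$, and each occurs at most twice.
\end{proof}

\subsection{Zero temperature model}
\begin{proof}[Proof of Proposition~\ref{pr:rigid} for $T=0$]
Choose $\eta>0$ such that $V^{**}\le-4\eta$ on $[-1-\eta,1+\eta]$. Fix a large $\ell$, let $t$ be much larger, and suppose that $\tau(t)<\tau\le1$. Put $n=8t$.

Take routes $\alpha^\pm$ on $[0,n+\ell]$ from Lemma~\ref{lem:route}, along lines through $(0,\mp2t)$ with slopes of sign $\pm$. Let $\Ex$ be the sum of their excesses, so that $\E\Ex\le C\tau$. We have $\alpha^+_0<0<\alpha^-_0$, and $\pm\alpha^\pm_k>3t$ for $k\ge n$.

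A minimizer for $\Phi_0(0)$ has zero excess and changes order with one of the routes by time $n$. The two routes also change order with each other. By at most two switches, as in Lemma~\ref{lem:switch}, we obtain for each sign a path from $(0,0)$ that coincides with $\alpha^\pm$ on $[n,n+\ell]$ and has excess at most $\Ex+2\kappa$. Continue these paths by minimizers to time $N$. Let $G^\pm$ be the infimum of $A^N$ over paths from $(0,0)$ with $\pm\gamma_k>R$ for $n<k<n+\ell$. Then
\begin{equation}\label{eq:tie}
\Phi_0(0)\le G^\pm\le\Phi_0(0)+\Ex+2\kappa .
\end{equation}

Call a stretch of $\ell$ steps \emph{regular} if its displacement is at most $(1+\eta)\ell$ in absolute value and $\mathcal A\ge-\eta\ell$ on it. We claim that the stretch of $\alpha^+$ on $[n,n+\ell]$ is regular with probability at least $3/4$.

The route $\alpha^+$ is part of a path of duration $L\ge200t$ with $\E\mathcal A\le L/t$. In particular, $\E\sum|\Delta_j\gamma|\le CL$ for that path. Cut it into blocks of duration $\ell$, with any of the $\ell$ possible offsets. The mean of $Y_k$ per block is at most $1$ for large $t$. By Lemma~\ref{lem:rate}(a), the means of $(g_k-Y_k)^+$ and of $g_k$ per block are at most $C\ell^\chi$. Moreover, $g_k\ge-C$ always, and Lemma~\ref{lem:mean} gives $g_k\ge c\ell$ if $|d_k|\ge(1+\eta/2)\ell$. Since $Y_k^-\le C+(g_k-Y_k)^+$, the mean fraction of irregular stretches is at most $C\ell^{\chi-1}$. Our stretch is uniformly distributed over at least $L/2$ positions, so the claim holds for large $\ell$.

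Now replace the layers $n<k<n+\ell$ on $x>R$ by independent copies, and let $\tilde G^+$ be the new value of $G^+$. By (F1), $(\tilde G^+,G^-)$ has the same law as $(G^+,G^-)$. So \eqref{eq:tie} gives
\[
\Prb(\tilde G^+\le G^--2\kappa-1)\le\Prb(\Ex\ge1)\le C\tau .
\]

On the other hand, suppose that the stretch is regular and $\Ex\le1$. The value of $V^{**}$ at its slope is a convex combination of two values of $V$ at bounded points. So its endpoints can be joined by a path with bounded steps and $\sum V\le-4\eta\ell+C$. This path stays in $x>R$ for large $t$. With conditional probability at least $p=\Prb(F_0(0)<\eta)^\ell>0$, the new potential is less than $\eta$ at all its interior points. Using this path instead of the stretch then saves at least $2\eta\ell-C\ge4\kappa+2$, and so
\[
\tilde G^+\le\Phi_0(0)-2\kappa-1\le G^--2\kappa-1 .
\]
Therefore $(3/4-C\tau)p\le C\tau$, which gives $\tau\ge c$.
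\end{proof}

\subsection{Positive temperature model}
\begin{proof}[Proof of Proposition~\ref{pr:rigid} for $T=1$]
Fix an integer $J$ with $\log J\ge\kappa+4$, and suppose that $\tau(t)<\tau\le1/(8J)$. Put $n=4Jt$. Lemma~\ref{lem:route} gives a route $\alpha$ on $[0,n]$ along a line of positive slope through the origin. It also gives routes $\alpha^1,\dots,\alpha^J$ along parallel lines of negative slope through the points $(0,3it)$. Each has mean excess at most $CJ\tau$. The route $\alpha$ changes order with every $\alpha^i$, and the routes $\alpha^i$ end in disjoint deterministic intervals $I_i$.

Let $e^{-u^i_k(x)}$ be the probability that the chain $\pi$ started at $(k,x)$ is in $I_i$ at time $n$. Lemma~\ref{lem:switch} gives $\E\langle u_0^i(\alpha_0)\rangle\le\kappa+3+CJ\tau$. But $\sum_ie^{-u_0^i}\le1$, so $J^{-1}\sum_iu_0^i\ge\log J$. Hence $CJ\tau\ge1$.
\end{proof}

\section{Construction of roads}\label{sec:roads}

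This section proves Proposition~\ref{pr:roads}. By reflection, it suffices to construct roads of positive slope. We write $v=v_+$.

\subsection{Costs of blocks along a polymer}
Negative costs cannot be much larger than $m$, since otherwise we could collect them and contradict $\Lambda\ge0$. To make this precise, fix a large constant $C_0$. For $b\in\Z$, consider the box $\{|x-b\ell|<C_0\ell\}$ in block $k$. Let $W_k(b)$ be the supremum of the negative parts of the costs of pieces of duration $\ell$ lying in this box. By \eqref{eq:lower}, $0\le W_k(b)\le C\ell$.

\begin{lemma}\label{lem:collect}
Let $z_0=0,z_1,\dots,z_{n-1}$ be random integers, possibly depending on $F$, with $|z_{k+1}-z_k|\le Q$. Then $\E\sum_kW_k(z_k)\le C_Q\,n\,m(\ell)$.
\end{lemma}
\begin{proof}
Fix an integer $P\ge2C_0+2R+8$ and a residue class modulo $P$. Keep only the boxes with $b$ in this class. Between consecutive kept boxes, there is a vertical lane of width $6\ell$ at distance at least $R$ from them.

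Build a new environment with the law of $F$ as follows. Insert $C_Q\ell$ new layers before each block, retain the potential in the kept boxes, and sample everything else from its conditional law given these boxes. By (F1), the new potential in the lanes and in the inserted layers is independent of $(F,z)$.

In block $k$, if the box $z_k$ is kept and $W_k(z_k)>0$, use a piece in it with cost at most $1-W_k(z_k)$. Otherwise, use the vertical piece with constraint $B_\ell$ in the nearest lane, whose mean cost is at most $m(\ell)$. Join these pieces by connectors in the inserted layers, starting from the origin. By Lemma~\ref{lem:mean}, the total mean cost is at least $-C$. So the mean sum of $W_k(z_k)$ over kept boxes is at most $C_Qn\,m(\ell)$. Now sum over the $P$ classes.
\end{proof}

The case $n=1$ bounds the negative part of the cost in the definition of $m$. Hence even the \emph{positive part} of the cost of a connector of duration $k$ has mean at most $Cm(k)$.

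\begin{lemma}\label{lem:typical}
For the polymer of slope $w$ and large $n$,
\[
\E\sum_kY_k^+\le Cn\big(m(\ell)+\ell\Lambda(w)\big).
\]
\end{lemma}
\begin{proof}
Put $b_k=\lfloor i_k/\ell\rfloor$. If $Y_k<0$, then $D_k\le C\ell$ by \eqref{eq:Ylower}. So $Y_k^-\le W_k(b_k)$ if $C_0$ is large enough.

Let $z_0=0$, and let $z_{k+1}$ be the integer closest to $b_{k+1}$ among those within $Q$ of $z_k$. Then
\[
|b_{k+1}-z_{k+1}|\le\big(|b_k-z_k|+|b_{k+1}-b_k|-Q\big)^+ .
\]
Summing over $k$ shows that the number of indices with $z_k\ne b_k$ is at most
\[
\frac2Q\sum_k|b_{k+1}-b_k|\,\mathbf 1_{\{|b_{k+1}-b_k|>Q/2\}} .
\]
For large $Q$, \eqref{eq:Ylower} bounds each term of the sum by $2Y_k^+/\ell$. Since $W\le C\ell$, a large constant $Q$ gives
\[
\sum Y_k^-\le\sum W_k(z_k)+\tfrac12\sum Y_k^+ .
\]
Thus $\sum Y_k^+\le2\sum Y_k+2\sum W_k(z_k)$. Apply \eqref{eq:sumY} and Lemma~\ref{lem:collect}.
\end{proof}

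\subsection{A speed limit}\label{sec:speed}
Let $K\ge1$ be an integer, and let $m(K\ell)\le\lambda\le\ell$. Call the edge from $(k,i)$ to $(k+1,i+d)$ \emph{open} if $Y_k(i,d,D)\le\lambda$ for some $D$. By \eqref{eq:Ylower}, this forces $|d|,D\le C_2\ell$, with an integer constant $C_2$.

Let $\xi$ be the largest position at step $K$ of a chain of open edges that starts in $[0,C_2\ell]$ at one of the steps $0,\dots,K$. The empty chain is allowed. Then $0\le\xi\le2C_2K\ell$. Every open chain that is at a position $\le0$ at step $0$ is at a position $\le\xi$ at step $K$: if it becomes positive, its first positive position is in $[0,C_2\ell]$.

\begin{lemma}\label{lem:speed}
$\E\xi\le\big(K\ell+C(K+\ell)\big)\,v(C\lambda/\ell)$.
\end{lemma}
\begin{proof}
Insert one new layer at each block boundary and $C\ell$ new layers at the beginning. The pieces along any open chain can now be glued. The chains do not depend on the junction layers, so each block costs at most $\lambda+C$ in mean.

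For each $k\le K$, choose the best chain starting at step $k$, using only blocks $k,\dots,K-1$. Join the origin to its starting point by a connector. This connector uses earlier layers, so the positive part of its cost has mean at most $Cm(K\ell)\le C\lambda$.

Use the best of these $K+1$ chains, and bound the cost of its connector by the sum of all $K+1$ positive parts. We reach a point $X\ge\xi$ at a deterministic time $n\in[K\ell,K\ell+C(K+\ell)]$, with mean cost at most $CK\lambda$. Lemma~\ref{lem:mean} gives $\Lambda(\E X/(n+1))\le C\lambda/\ell$.
\end{proof}

\begin{lemma}\label{lem:thin}
There are $C_3,p_0>0$ with the following property. Let $S$ and $\delta$ be powers of $2$, with $\delta$ small enough. Let $w\in[1,2]$ and suppose that
\[
M\ge m(S),\qquad S\Lambda(w)\le M,\qquad \delta^{-21}M\le S,\qquad v(\delta^{-21}M/S)\le w+\delta .
\]
Then, with probability at least $p_0$, some piece on the time interval $[0,S]$ has cost less than $C_3M$ and lies in the tube $|x-wk|<C_3\delta S$.
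\end{lemma}
\begin{proof}
Put $t=\delta S$, $K=\delta^{-4}$, $\ell=S/K^2$ and $\lambda=K^3M$. Then $\lambda/\ell=\delta^{-20}M/S\le\delta$ and $\ell\ge K$. Lemma~\ref{lem:speed} gives
\begin{equation}\label{eq:xi}
\E\xi\le K\ell(w+C\delta).
\end{equation}
Let $\gamma$ be the polymer of slope $w$ on $[0,nS]$, with $n$ large. Each \emph{large block} of duration $S$ consists of $K$ \emph{groups}, each made of $K$ \emph{small blocks} of duration $\ell$. Below, $D_k$ and $Y_k$ refer to the large blocks.

\emph{Step 1: closed edges are rare.}
By Lemma~\ref{lem:typical}, the mean of $Y^+$ per small block is at most $CM$. So the mean fraction of large blocks in which the skeleton of $\gamma$ uses a closed edge is at most $CK^2M/\lambda\le C\delta$.

\emph{Step 2: fast open chains are rare.}
Consider open chains that start at a given group boundary, at or to the left of a given integer. Their advance past that integer in $j\le K$ groups is at most a sum of $j$ independent copies of $\xi$. By \eqref{eq:xi} and Hoeffding's inequality, this sum exceeds $jK\ell(w+C\delta)+t$ with probability at most $e^{-c\delta^2K}$.

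Let $\mathcal S_k(b)$ be the event that, in the large block $k$, some open chain starts at a group boundary within $CS$ of $bS$ and advances by more than $jK\ell(w+C\delta)+2t$ in $j$ groups, for some $j$. Round its starting point up to a multiple of $t$. A union bound gives
\[
\Prb(\mathcal S_k(b))\le CK^2\delta^{-1}e^{-c\delta^2K}\le e^{-1/\delta}.
\]
These events are independent for distinct $k$. The sequence $b_k=\lfloor\gamma_{kS}/S\rfloor$ has entropy at most $Cn$. Applying \eqref{eq:entropy} to $\sum_k(\delta^{-1}\mathbf 1_{\mathcal S_k(b_k)}-\log2)$ shows that the mean fraction of $k$ for which $\mathcal S_k(b_k)$ occurs is at most $C\delta$.

\emph{Step 3: the polymer is straight.}
Call a large block exceptional if it is counted in Step 1 or Step 2. By \eqref{eq:Ylower}, $D_k$ is at most $CS$ plus the sum of $Y^+$ over the small blocks in block $k$. So the exceptional blocks contribute at most $Cn(\delta S+K^2M)\le Cnt$ to $\E\sum D_k$.

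In a nonexceptional block, $\gamma$ moves by at most $CK\ell\le Ct$ within each group. Therefore,
\[
\gamma_{j'}-\gamma_j\le w(j'-j)+Ct\qquad\text{for } kS\le j\le j'\le(k+1)S .
\]
Put $\Theta_k=\gamma_{(k+1)S}-\gamma_{kS}-wS$. On such a block, this inequality gives $\Theta_k\le Ct$ and $D_k\le|\Theta_k|+Ct$. On every block, $|\Theta_k|\le D_k+1$. Hence $\E\sum\Theta_k^+\le Cnt$. Since $\sum\Theta_k=0$, we conclude that
\[
\E\sum_k|\Theta_k|\le Cnt,\qquad \E\sum_kD_k\le Cnt .
\]

\emph{Step 4: passing to a fixed tube.}
The sequence $j_k=\lfloor(\gamma_{kS}-wkS)/t\rfloor$ has entropy at most $Cn$, by Step 3. By Step 3 and Lemma~\ref{lem:typical} for large blocks, at least $n/2$ blocks in mean have both $D_k\le Ct$ and $Y_k\le CM$. For large $C_3$, each of them realizes the translate by $(kS,wkS+j_kt)$ of the event in the lemma.

Let $p$ be the probability of that event. Then $p>0$. Apply \eqref{eq:entropy}, with $\log(1/p)$ times the indicator of the translated event, minus $\log2$, in each block. We get $\frac n2\log(1/p)-n\log2\le Cn$. Thus $p\ge p_0$.
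\end{proof}

\subsection{Proof of Proposition~\ref{pr:roads}}
It remains to turn a bound that holds with positive probability into a bound on the mean. We use a sequence of spare lanes.

Put $w=v(r)$ and $t=\delta S$. Choose $I$ with $4s\le2^I<8s$, and set $S_i=4^{-i}S$ and $t_i=\delta S_i$ for $0\le i\le I$. Since $\delta^{-21}M/S_i\le s^{45}r$, Lemma~\ref{lem:thin} applies to every $S_i$, with the same $w,\delta,M$. For large $s$, all $t_i$ are integers larger than $R$.

\emph{Sites.} A site of level $i$ is a parallelogram of duration $S_i$, slope $w$ and half-width $Bt_i$, where $B$ is a large integer constant. It is \emph{open} if it contains a piece of duration $S_i$ and cost less than $C_3M$. A site contains many tubes from Lemma~\ref{lem:thin} at mutual distance at least $R$. So we can choose $B$ such that it is closed with probability at most $32^{-4}$.

\emph{Lanes.} Lane $i$ consists of $4^i$ rows of sites of level $i$. Each row is followed by a gap of duration $32Bt_i$. The axis of a row has slope $w$, and it starts at the spatial position where the previous axis ended. Row $k$ has sites centered at offsets $3Bt_ij$ from its axis, for $|j|\le2^i$ and $k+j$ even. These sites are independent. Any piece in site $(k,j)$ can be joined to any piece in site $(k+1,j\pm1)$ by a connector in the gap. We leave the last gap empty.

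Every lane has duration $S+32Bt$. Lane $i$, including its connectors, lies within $C2^{-i}t$ of a line of slope $w/(1+32B\delta)$, and this slope does not depend on $i$. We add a final lane, consisting of one straight piece of the same slope and of duration $S$. Since the widths are summable, all lanes fit side by side, at mutual distance at least $R$, in a tube of width $Ct$.

\emph{The road.} Use the first lane that is crossed by a path of open sites, or the final lane if there is none. Attach the chosen crossing to deterministic endpoints by two connectors of duration at most $Ct$, in layers before and after the lanes. We choose the endpoints $(0,0)$ and $(L,wS)$, where $S\le L\le S+Ct$. The resulting piece lies within $Ct$ of the segment joining them. The slope $wS/L$ is in $[\frac34,\frac54]$ if $\delta_0$ is small.

All choices are determined by the potential in the sites. The connectors and the final lane are independent of this potential, because they are separated from every site in time or by distance $R$ in space. So using lane $i$ costs at most $C4^iM$ in conditional mean, and using the final lane costs at most $CS$. By Lemma~\ref{lem:perc}, lane $i$ has no open crossing with probability at most $4^i2^{-2^i}$. The total mean cost is therefore at most
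\[
CM+CM\sum_{i=1}^I4^i\,4^{i-1}2^{-2^{i-1}}+CS\,4^I2^{-2^I}\le CM .
\]
Thus $\rho(t',L,wS/L)\le CM$ for every $t'\ge C_1\delta S$. If also $t'\le S/200$, this road is admissible in the definition of $\tau(t')$. Together with its counterpart of negative slope, it gives $\tau(t')\le C_1t'M/S$. \qed

\section{Proof of an auxiliary lemma}\label{sec:aux}

The following is a version of the standard contour estimate for oriented percolation, see \cite{D}.

\begin{lemma}\label{lem:perc}
Let $h\ge1$. Let the sites $(k,j)$ with $0\le k<n$, $|j|\le h$ and $k+j$ even be closed independently, each with probability at most $32^{-4}$. Allow the steps $(k,j)\to(k+1,j\pm1)$. The probability that no open path joins row $0$ to row $n-1$ is at most $n2^{-h}$.
\end{lemma}
\begin{proof}
Extend the lattice to all $k\in\Z$, with time drawn upward. Call a site \emph{reached} if $k\le0$, or if it follows an open reached site of the rows $0,\dots,n-1$ by one step. If there is no open crossing, no site with $k\ge n$ is reached.

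Tile the strip $|j|\le h$ by the diamonds $|\Delta k|+|\Delta j|\le1$ centered at the sites. Orient the edges between reached and unreached tiles so that the reached tile is on the right. These edges contain a self-avoiding directed path from the left side of the strip to the right side. It has $l\ge2h$ edges, and at least $l/2$ of them point to the right.

Below each such edge is a reached site with an unreached successor, and this site must be closed. Each site lies below two edges. So the path determines at least $l/4$ distinct closed sites. There are at most $2n4^l$ possible paths with $l$ edges. The probability in question is therefore at most $\sum_{l\ge2h}2n4^l32^{-l}\le n2^{-h}$.
\end{proof}

\begin{thebibliography}{BD23b}

\bibitem[Ale97]{A} K.~S. Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. 25 (1997), 30--55.

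\bibitem[AB26]{AB} S. Armstrong and A. Bou-Rabee, \emph{Curvature and variance in lattice first-passage percolation}, manuscript, 2026.

\bibitem[Bak16]{B16} Y. Bakhtin, \emph{Inviscid Burgers equation with random kick forcing in noncompact setting}, Electron. J. Probab. 21 (2016), paper 37.

\bibitem[BD23a]{BD} Y. Bakhtin and D. Dow, \emph{Differentiability of the shape function for directed polymers in continuous space}, arXiv:2303.04224.

\bibitem[BD23b]{BD2} Y. Bakhtin and D. Dow, \emph{Differentiability of the effective Lagrangian for Hamilton--Jacobi--Bellman equations in dynamic random environments}, arXiv:2305.17276.

\bibitem[BE26]{BE} Y. Bakhtin and B. Edidin, \emph{Differentiability of shape function for piecewise smooth Lagrangians in Poissonian random environments}, arXiv:2610.29966.

\bibitem[BL19]{BL} Y. Bakhtin and L. Li, \emph{Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation}, Comm. Pure Appl. Math. 72 (2019), 536--619.

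\bibitem[DH14]{DH} M. Damron and J. Hanson, \emph{Busemann functions and infinite geodesics in two-dimensional first-passage percolation}, Comm. Math. Phys. 325 (2014), 917--963.

\bibitem[Dur84]{D} R. Durrett, \emph{Oriented percolation in two dimensions}, Ann. Probab. 12 (1984), 999--1040.

\bibitem[DL81]{DL} R. Durrett and T.~M. Liggett, \emph{The shape of the limit set in Richardson's growth model}, Ann. Probab. 9 (1981), 186--193.

\bibitem[HM95]{HM} O. H\"aggstr\"om and R. Meester, \emph{Asymptotic shapes for stationary first passage percolation}, Ann. Probab. 23 (1995), 1511--1522.

\bibitem[JRS26]{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, \emph{Differentiability of the shape function in the planar corner growth model}, arXiv:2611.33433.

\bibitem[Ope26]{OAI} OpenAI, \emph{Strict convexity and differentiability of the planar exponential first-passage limit shape}, preprint, September 2026, \texttt{github.com/openai/math}.

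\end{thebibliography}

\end{document}
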